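\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\tc}{\tilde c}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Equilibrium measures for toral automorphisms]{Equilibrium measures for nonhyperbolic toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an ergodic toral automorphism with two-dimensional center has exactly one equilibrium measure for every potential of class $C^{1+\epsilon}$. For a totally irreducible automorphism with center of any dimension, we prove that every H\"older potential has at most one ergodic equilibrium measure of positive entropy. Neither result restricts the size of the potential or its behavior along the center. They address a question of Spatzier and Visscher.
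\end{abstract}

\maketitle

\section{Introduction}

A chaotic map $A$ has a great many invariant probability measures, and thermodynamic formalism selects among them by means of a continuous function $\varphi$, the \textit{potential}. The \textit{pressure} of $\varphi$ is
\[
P(\varphi)=\sup_\mu\Big(h(\mu)+\int\varphi\,d\mu\Big),
\]
where $\mu$ runs over the invariant probability measures and $h(\mu)$ is the entropy. A measure attaining the supremum is an \textit{equilibrium measure}. For a $C^\infty$ map of a compact manifold such measures exist \cite{Newhouse}, and almost every ergodic component of one is again one. The basic problem is uniqueness.

Bowen solved this problem for transitive Anosov diffeomorphisms, where each H\"older potential has a single equilibrium measure \cite{Bowen}. The simplest examples to which his theory does not apply are the ergodic automorphisms $A\in GL(d,\Z)$ of $\T^d=\R^d/\Z^d$ with eigenvalues of modulus one. We write $E^c$ for the corresponding central subspace. These maps are not expansive, and they lack Bowen's specification property \cite{Lind}. Nearby orbits on a central leaf can stay at constant distance while their Birkhoff sums separate linearly. Spatzier and Visscher \cite{SV} asked whether equilibrium measures are nevertheless unique for these automorphisms. When the center is two-dimensional, the answer is yes for all smooth potentials.

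For $0<\alpha\le1$, let $C^\alpha$ denote the $\alpha$-H\"older functions. For $1<\alpha\le2$, let it denote the functions with $(\alpha-1)$-H\"older derivative.

\begin{theoremA}\label{smooth}
Let $A$ be an ergodic automorphism of $\T^d$ with $\dim E^c=2$. Then every potential of class $C^\alpha$, $\alpha>1$, has a unique equilibrium measure. This measure is ergodic, has positive entropy, and has full support.
\end{theoremA}

Together with Bowen's theorem, this covers every ergodic automorphism of a torus of dimension at most five. For centers of higher dimension and for rougher potentials we have the following result. Recall that $A$ is \textit{totally irreducible} if all its positive powers have irreducible characteristic polynomial over $\mathbb Q$.

\begin{theoremA}\label{holder}
Let $A$ be an ergodic, totally irreducible automorphism of $\T^d$, and let $\varphi$ be H\"older continuous. Then $\varphi$ has at most one ergodic equilibrium measure of positive entropy, and such a measure has full support. In particular, the equilibrium measure is unique if $\sup_\mu\int\varphi\,d\mu<P(\varphi)$, and hence if $\max\varphi-\min\varphi<h_{top}(A)$.
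\end{theoremA}

Whether equilibrium measures of zero entropy occur at all depends on one inequality, in which no potential appears.

\begin{theoremA}\label{criterion}
Let $A$ be ergodic, totally irreducible and not hyperbolic, and let $0<\alpha\le2$. The following are equivalent.
\begin{enumerate}
\item Some $C^\alpha$ potential has more than one equilibrium measure.
\item Some $C^\alpha$ potential has an equilibrium measure of zero entropy.
\item There is $C>0$ such that every invariant probability measure $\eta$ satisfies
\begin{equation}\label{freeze}
h(\eta)\le C\int d(x,0)^\alpha\,d\eta(x).
\end{equation}
\end{enumerate}
\end{theoremA}

We disprove \eqref{freeze} when $\dim E^c=2$ and $\alpha>1$, and we do not decide it in the other cases. Our construction uses sparse integer polynomials that are very small at the central eigenvalues. It suggests that the remaining cases are a problem in Diophantine approximation.

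Let us compare these statements with earlier work. Berg showed that Haar measure is the only measure of maximal entropy of an ergodic toral automorphism \cite{Berg}. Lindenstrauss and Schmidt showed that, in the totally irreducible case, singular invariant measures have finite conditional measures on central leaves \cite{LS}. Spatzier and Visscher proved uniqueness for certain frame flows and Heisenberg automorphisms when the potential is constant on the isometric fibers \cite{SV}. The theories of Climenhaga, Pesin and Zelerowicz \cite{CPZ} and of Carrasco and Rodriguez Hertz \cite{CRH} treat more general systems with a neutral center, but they also impose conditions on the potential along the center. The criterion of Climenhaga and Thompson \cite{CT} requires the obstructions to expansivity to have less than full pressure, whereas here expansivity fails at every point. We know of no earlier uniqueness theorem that covers all smooth potentials for a nonhyperbolic ergodic toral automorphism.

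The proof of Theorem~\ref{holder} glues together orbit segments of two equilibrium measures. Joining segments of length $T$ costs about $C\log T$ in free energy, because their central coordinates must be matched with polynomial accuracy. The freedom to choose the time of the junction gains only about $\log T$ in entropy. Pavlov identified this logarithmic threshold for expansive systems \cite{Pavlov}, and our final step is in the spirit of his work. Our main task is to bring the cost far below the threshold.

We do so by showing that the central coordinate of an equilibrium measure is almost uniformly distributed on small scales. First, maximality of the free energy forces an approximate Markov property. Positive entropy then supplies pairs of paths with the same initial and final states and slightly different central displacements. The differences are almost periods of the distribution of the central coordinate. Finally, $A$ rotates these almost periods, and an exponential sum estimate shows that no high frequency is compatible with all of them. This is a quantitative relative of the argument of Katok and Spatzier \cite{KS}, used also in \cite{LS,SV}, that recurrence along an isometric foliation produces invariance of conditional measures.

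\section{Preliminaries}\label{sec:prelim}

The letters $C$ and $\kappa$ denote large and small positive constants, which may change from line to line. They may depend on $A$, on the potential and on the invariant measures under discussion, but not on the parameters $n,T,K,M$ used below. We write $H$ for Shannon entropy, $I$ for mutual information and $\E$ for expectation. The norm $\|\cdot\|$ is total variation, normalized as the $L^1$ norm of densities, and $\tau_v$ is translation by $v$. We use the inequalities of Fano and Pinsker in their standard forms \cite{CoverThomas}. The potential $\varphi$ is always H\"older, $P=P(\varphi)$, and $\varphi_T=\sum_{0\le t<T}\varphi\circ A^t$.

\subsection{The central direction}
The hyperbolic case of Theorem~\ref{holder} is Bowen's theorem. In all the other cases of our theorems, $A$ satisfies the following hypothesis, which we assume from now on.
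\begin{itemize}
\item[(H)] $A$ is ergodic and $E^c\ne0$. The eigenvalues of modulus one are simple and Galois conjugate, and no quotient of two distinct ones is a root of unity.
\end{itemize}
Write $\R^d=E^s\oplus E^c\oplus E^u$ and $u=u^s+u^c+u^u$. Identify $E^c$ with $\C^k$ so that $A$ acts on it by $R=\operatorname{diag}(\omega_1,\dots,\omega_k)$, and use a Euclidean norm on $\R^d$ that is standard on $\C^k$.

There is a rational invariant splitting $\R^d=V_1\oplus V_2$ with $E^c\subset V_1$ and $A|_{V_1}$ irreducible. By Kronecker's theorem, $V_1\neq E^c$. Let $X_1,X_2$ be the corresponding subtori and let $\pi:\T^d\to\T^d/X_2$ be the quotient map. If $A$ is irreducible, $\pi$ is the identity.

The first part of the next lemma is a form of Katznelson's lemma \cite{Katznelson}.

\begin{lemma}\label{arith}
\begin{enumerate}
\item[(a)] If $B\in\Z^d\setminus V_2$, then each complex coordinate of $B^c$ has modulus at least $|B|^{-d}/C$.
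\item[(b)] For $0<\delta<1/2$, every point of $\T^d$ has a lift $e\in\R^d$ with $|e^c|\le\delta$ and $|e|\le\delta^{-C}$.
\item[(c)] For $p\in\Z^k$, the number $\omega^p=\prod\omega_j^{p_j}$ either equals $1$ or satisfies $|\omega^p-1|\ge(2+|p|)^{-C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a fixed factor, a coordinate of $B^c$ is an algebraic integer whose conjugates are the eigencoordinates of $B$ in $V_1$. These are $O(|B|)$, and their product is a nonzero integer. This gives (a).

For (b), the pigeonhole principle gives a nonzero $B\in\Z^d\cap V_1$ with $|B^c|\le\delta/(2k)$ and $|B|\le\delta^{-C}$. By (a) and Vandermonde's formula, the vectors $R^jB^c$, $0\le j<2k$, form a real basis of $E^c$ with determinant at least $\delta^C$ in modulus. Take a bounded lift of the point and expand its central component in this basis. Round the coefficients to integers and subtract the corresponding combination of the $A^jB$.

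Part (c) is Baker's bound for linear forms in logarithms \cite[Theorem 3.1]{Baker}.
\end{proof}

\begin{lemma}\label{expsum}
For each $K\ge1$ there is $\sigma>0$ such that, for large $T$ and all $z\in\C^k$ with $T\le|z|\le T^K$,
\[
\Theta(z):=\Big|\frac1T\sum_{0\le t<T}\exp\Big(2\pi i\operatorname{Re}\sum_jz_j\omega_j^t\Big)\Big|\le T^{-\sigma}.
\]
\end{lemma}

\begin{proof}
We first treat smaller $z$, with $|z|\ge1$. Let $\mathbb G$ be the closed subgroup of the $k$-torus generated by $(\omega_1,\dots,\omega_k)$. Expand $f(u)=\exp(2\pi i\operatorname{Re}\sum z_ju_j)$ in a Fourier series on that torus. By Lemma~\ref{arith}(c), the average in question differs from $\int_{\mathbb G}f$ by at most $C|z|^C/T$.

By (H), the $2k$ characters $u_j^{\pm1}$ are distinct on the identity component of $\mathbb G$, and hence on some circle subgroup. On each coset of this circle, the phase of $f$ is a trigonometric polynomial of fixed degree, with mean zero and coefficient norm comparable to $|z|$. Van der Corput's lemma \cite[Chapter VIII]{Stein} bounds the integral by a negative power of $|z|$. So there is $\gamma\in(0,1)$ with
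\begin{equation}\label{base}
\Theta(z)\le C|z|^{-\gamma}\qquad\text{for }1\le|z|\le T^\gamma .
\end{equation}

Fix a small $\epsilon>0$. By Dirichlet's theorem there is $1\le q\le T^\epsilon$ with $|\omega_j^q-1|\le CT^{-\epsilon/k}$ for all $j$. Put $L=\lfloor T^{\epsilon/(3k)}\rfloor$. If $\epsilon$ is small enough, Lemma~\ref{arith}(c) gives
\[
T^{-\gamma/2}\le|\omega_j^{lq}-1|\le T^{-\epsilon/(2k)}\qquad(1\le l\le L).
\]
Averaging over the shifts $t\mapsto t+lq$ and applying Cauchy--Schwarz, we get
\[
\Theta(z)^2\le C\Big(\frac1L+\frac{Lq}T+\max_{1\le l\le L}\Theta\big((R^{lq}-1)z\big)\Big).
\]
Iterate this until the argument first has norm at most $T^\gamma$. That takes at most $1+2kK/\epsilon$ steps, and the norm is then at least $T^{\gamma/2}$. Now apply \eqref{base}.
\end{proof}

\subsection{Digits}
We will consider at most two invariant measures at a time. Choose a translate $F$ of $[0,1)^d$ such that each of them gives mass at most $C\sqrt s$ to the $s$-neighborhood of $\partial F$ in $\T^d$, for all $s>0$. Almost every translate will do, because $\dist(\cdot,\partial F)^{-1/2}$ is then integrable by Fubini's theorem. Let $\bar x\in F$ represent $x\in\T^d$, and put
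\[
a(x)=\overline{Ax}-A\bar x\in\Z^d,\qquad a_t=a(A^tx),\qquad c_t=\big(\overline{A^tx}\big)^c .
\]
The \textit{digits} $a_t$ take finitely many values. The \textit{central coordinates} $c_t$ are bounded, and
\begin{equation}\label{walk}
c_{t+1}=Rc_t+a_t^c .
\end{equation}
For an interval $J\subset\Z$ write $a_J=(a_t)_{t\in J}$. If $x$ and $y$ have the same $a_{[-n,n)}$, then $A^{\pm n}(\bar x-\bar y)$ is bounded. The stable and unstable components of $\bar x-\bar y$ are therefore $O(e^{-\kappa n})$.

Let $x$ be distributed according to an invariant measure $\mu$. By averaging over translates, choose for each $n$ a grid $\Q_n$ of cubes of side $2^{-n}$ in $E^c$ with
\begin{equation}\label{grid}
\mu\{\dist(c_0,\partial\Q_n)\le2^{-3n/2}\}\le C2^{-n/2}.
\end{equation}
Write $\Q_n(c)$ for the cube containing $c$. By \eqref{grid} and Fano's inequality,
\begin{equation}\label{fano}
H(\Q_n(c_t)\mid Y)\le Ce^{-\kappa n}\quad\text{if $Y$ determines $c_t$ to within $C4^{-n}$.}
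\end{equation}

Knowing the central coordinate exactly does not reduce the entropy of a new digit below $h(\mu)$.

\begin{lemma}\label{lower}
For every $j\ge0$, both $H(a_0\mid a_{[-j,0)},c_0)$ and $H(a_{-1}\mid a_{[0,j)},c_0)$ are at least $h(\mu)$. Consequently $H(a_{[0,T)}\mid c_0)\ge Th(\mu)$.
\end{lemma}

\begin{proof}
For $t\ge n$, the data $a_{[0,t+n)}$ and $\Q_n(c_0)$ locate $A^tx$ to within $Ce^{-\kappa n}$. Apply Fano's inequality to any finite partition with null boundary and let $n\to\infty$. This shows that $h(\mu)\le\lim T^{-1}H(a_{[0,T)})$. Next, by \eqref{walk} and \eqref{fano},
\begin{align*}
H(a_{[0,T)})&\le H(\Q_{2n}(c_0))+\sum_{0\le t<T}H\big(a_t\mid a_{[0,t)},\Q_{2n}(c_0)\big)\\
&\le C(n+j)+T\Big(H\big(a_0\mid a_{[-j,0)},\Q_n(c_0)\big)+Ce^{-\kappa n}\Big).
\end{align*}
Divide by $T$, let $T\to\infty$, and then let $n\to\infty$. This gives the first bound. Reading the digits backward gives the second, and the chain rule gives the last.
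\end{proof}

For a random sequence $y=(y_t)_{0\le t<T}$ in $\T^d$, not necessarily an orbit, define its \textit{free energy} by
\[
\mathcal F(y)=H\big((a(y_t))_{0\le t<T}\big)+\sum_{0\le t<T}\E\,\varphi(y_t).
\]

\begin{lemma}\label{compare}
There is $\kappa_1\in(0,1)$ with the following property. Let $x,y$ be two such random sequences. Suppose that, except for $L$ fixed values of $t$, the law of $y_t$ is one of the invariant measures for which $F$ was chosen. Then
\[
\mathcal F(x)\ge\mathcal F(y)-CL-C\sum_t\big(\E\,d(x_t,y_t)\big)^{\kappa_1}.
\]
\end{lemma}

\begin{proof}
The loss is at most the sum over $t$ of $H(a(y_t)\mid a(x_t))+\E|\varphi(x_t)-\varphi(y_t)|$, and each term is bounded. Let $t$ be nonexceptional and put $s^2=\E\,d(x_t,y_t)$. If $a(x_t)\ne a(y_t)$, then either $d(x_t,y_t)>s$, or one of $y_t,Ay_t$ is within $Cs$ of $\partial F$. This has probability at most $C\sqrt s$. Now use Fano's inequality and the H\"older continuity of $\varphi$.
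\end{proof}

\subsection{Pressure}
Suppose that $y_{t+1}=Ay_t+e_t$ modulo $\Z^d$, with \textit{jumps} $e_t\in\R^d$ that need not be small. Then
\[
x_t=y_t-\sum_{j<t}A^{t-1-j}(e_j^s+e_j^c)+\sum_{j\ge t}A^{t-1-j}e_j^u
\]
is an orbit. We call it the \textit{shadow} of $y$. It satisfies
\begin{equation}\label{shadow}
d(x_t,y_t)\le\Big|\sum_{j<t}R^{t-1-j}e_j^c\Big|+C\sum_je^{-\kappa|t-j|}|e_j| .
\end{equation}
The next lemma uses a quantitative form of the weak specification property of Marcus \cite{Marcus}.

\begin{lemma}\label{pressure}
There is $C_0$ such that, for each $\epsilon>0$ and all large $T$, every $(T,\epsilon)$-separated set $E$ satisfies
\begin{equation}\label{partition}
\sum_{z\in E}e^{\varphi_T(z)}\le T^{C_0}e^{TP}.
\end{equation}
Moreover, for large $T$, every random orbit $x$ of length $T$ satisfies
\begin{equation}\label{free}
\mathcal F(x)\le TP+C_0\log T.
\end{equation}
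\end{lemma}

\begin{proof}
Let $\delta=T^{-1/\theta}$, where $\theta$ is a H\"older exponent of $\varphi$. Given $z_1,\dots,z_m\in E$, concatenate the segments $(A^tz_i)_{-L\le t<T+L}$. By Lemma~\ref{arith}(b), we can choose the jumps one after another, of norm at most $\delta^{-C}$, so that the first term of \eqref{shadow} never exceeds $\delta$. For a suitable $L=O(\log T)$, the shadow is within $2\delta$ of $A^tz_i$ for $0\le t<T$ in each segment. The shadows are therefore $\epsilon/2$-separated, and their Birkhoff sums are at least $\sum_i(\varphi_T(z_i)-C\log T)$. Letting $m\to\infty$ gives
\[
(T+2L)P\ge\log\sum_{z\in E}e^{\varphi_T(z)}-C\log T,
\]
which proves \eqref{partition}.

Now fix a small $\epsilon$. A $(T,\epsilon)$-Bowen ball lifts to a set $\{\bar z+u:|A^tu|\le\epsilon,\ 0\le t<T\}$. On this set, $a_{[0,T)}$ is determined by the position of $u$ relative to $O(T)$ hyperplanes, so it takes $O(T^d)$ values. For each word $w$ that occurs, choose a point with that word at which $\varphi_T$ is within $1$ of its supremum $\Phi(w)$ over such points. Select a maximal separated subset of these points greedily, in decreasing order of $\varphi_T$. Then \eqref{partition} gives $\sum_we^{\Phi(w)}\le T^Ce^{TP}$. By Jensen's inequality, $\mathcal F(x)\le\log\sum_we^{\Phi(w)}$. Increasing $C_0$ gives \eqref{free}.
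\end{proof}

\section{Equilibrium measures and the central coordinate}\label{sec:central}

Let $\mu$ be an ergodic equilibrium measure for $\varphi$, and let $x$ have law $\mu$. Let $\zeta$ be an independent random vector with a fixed smooth radial density supported in the unit ball of $E^c$. For $\rho>0$ put
\[
\tc_t=c_t+\rho R^t\zeta,\qquad S^n_t=\big(a_{[t-n,t+n)},\Q_n(\tc_t)\big),\qquad S^n=S^n_0 .
\]
The process $(a_t,\tc_t)$ is stationary and satisfies \eqref{walk}. The \textit{state} $S^n$ takes at most $2^{Cn}$ values. Let $\lambda$ be the law of $\tc_0$, and let $\lambda_Y$ be its conditional law given a finite-valued random variable $Y$. The goal of this section is the following regularity statement.

\begin{theorem}\label{regular}
Suppose that $h(\pi_*\mu)>0$. There is $C_1$ such that, for every sufficiently large $K$ and with $\rho=2^{-Kn}$,
\[
\sup\big\{\|\tau_u\lambda-\lambda\|:\ u\in E^c,\ |u|\le2^{-C_1n}\big\}\longrightarrow0\qquad\text{as }n\to\infty.
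\]
\end{theorem}

The point is that $C_1$ does not depend on $K$.

\subsection{An approximate Markov property}
In this section, the equilibrium property is used only in the following proposition.

\begin{proposition}\label{markov}
There is $\kappa_0>0$ such that, for $\rho\le2^{-n}$ and every interval $J\supset[-n,n)$,
\[
I(\tc_0;a_J\mid S^n)\le C|J|e^{-\kappa_0n}.
\]
\end{proposition}

\begin{proof}
Let $U^n=(a_{[-n,n)},\Q_n(c_0))$, a function on the torus. We first show that
\begin{equation}\label{predict}
H(a_n\mid U^n)\le h(\mu)+Ce^{-\kappa n},\qquad H(a_{-n-1}\mid U^n)\le h(\mu)+Ce^{-\kappa n}.
\end{equation}
Define a Markov chain on the torus as follows. Draw $y_0$ from $\mu$, and draw $y_{t+1}$ from $\mu$ conditioned on $U^n(y_{t+1})=U^n(Ay_t)$. Every $y_t$ has law $\mu$, and the jumps are $O(e^{-\kappa n})$.

We have $a(y_{t+j})=a_j(y_t)$ for $|j|\le n$. The digits preceding $a(y_{t+n})=a_n(y_t)$ are determined by $U^n(y_t)$ and $y_0,\dots,y_{t-1}$. Given $U^n(y_t)$, the point $y_t$ is independent of its predecessors. Hence the first $T$ points of the chain satisfy
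\[
\mathcal F(y)\ge(T-n)H(a_n\mid U^n)+T\int\varphi\,d\mu .
\]
The shadow is within $CTe^{-\kappa n}$ of $y$. By Lemma~\ref{compare} and \eqref{free},
\[
\mathcal F(y)\le TP+C_0\log T+CT(Te^{-\kappa n})^{\kappa_1}.
\]
Take $T=\lfloor e^{\kappa n/2}\rfloor$ and use $P=h(\mu)+\int\varphi\,d\mu$. This gives the first half of \eqref{predict}. For the second, read the digits backward. The digits following $a(y_{t-n})=a_{-n-1}(Ay_t)$ are determined by $U^n(Ay_t)$ and the successors of $y_t$. Given $U^n(Ay_t)$, the point $y_t$ is independent of its successors, so the same argument applies.

Now enlarge $[-n,n)$ to $J$ one digit at a time. Adding $a_t$ to $a_{[j,t)}$ contributes to the mutual information the amount
\[
H\big(a_t\mid a_{[j,t)},\Q_n(\tc_0)\big)-H\big(a_t\mid a_{[j,t)},\tc_0\big).
\]
The second entropy is at least $H(a_t\mid a_{[j,t)},c_t,\zeta)\ge h(\mu)$, by Lemma~\ref{lower}. Put $m=\lfloor n/2\rfloor$. The data in the first entropy determine $a_{[t-2m,t)}$, and they determine $c_{t-m}$ to within $C4^{-m}$. By \eqref{fano} and \eqref{predict}, that entropy is at most $h(\mu)+Ce^{-\kappa m}$. Digits added on the left are handled in the same way.
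\end{proof}

\subsection{Almost periods}
For the rest of the section we assume that $h(\pi_*\mu)>0$. We fix a large $K$, put $\rho=2^{-Kn}$, and let $n\to\infty$. All other objects may depend on $n$. A limit proved for every sequence of choices is automatically uniform in those choices.

Call an interval $J$ \textit{$n$-admissible} if $J\supset[-n,n)$ and $|J|\le e^{\kappa_0n/2}$. For such intervals, $I(\tc_0;a_J\mid S^n)\to0$. Let $p_J(w,c)$ be the joint density of $(a_J,\tc_0)$. For a random vector $v\in E^c$ put
\[
D_J(v)=\frac{p_J(a_J,\tc_0+v)}{p_J(a_J,\tc_0)} .
\]
This ratio lets us transfer an almost period from one conditioning to another.

\begin{lemma}\label{ratio}
Let $Y$ be a finite-valued function of $(a_J,\tc_0)$ with $I(\tc_0;a_J\mid Y)\to0$. Suppose that, with probability tending to one, $v$ agrees with a function of $(a_J,Y)$, and replacing $\tc_0$ by $\tc_0+v$ does not change $Y$. Then $D_J(v)\to1$ in probability if and only if $\E\|\tau_v\lambda_Y-\lambda_Y\|\to0$.
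\end{lemma}

\begin{proof}
We may assume that $v$ is a function of $(a_J,Y)$. Let $q$ be the conditional density of $\tc_0$ given $(a_J,Y)$. By Pinsker's inequality, $\E\|q-\lambda_Y\|\to0$. The ratio $D=q(\tc_0+v)/q(\tc_0)$ equals $D_J(v)$ with probability tending to one. Finally, conditionally on $(a_J,Y)$,
\[
\E|1-D|\le\|\tau_vq-q\|=2\,\E\max(1-D,0). \qedhere
\]
\end{proof}

\begin{lemma}\label{periods}
Let $T=\lfloor e^{\kappa_0n/4}\rfloor$. There is a set $\mathcal V\subset E^c$ of at most $n^C$ vectors, each of norm at most $8^{-n}$ and with all complex coordinates of modulus at least $2^{-Cn}$, and there are $\mathcal V$-valued random vectors $v_t$ such that
\[
\max_{0\le t<T}\E\big\|\tau_{R^{-t}v_t}\lambda_{S^n}-\lambda_{S^n}\big\|\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Consider the displacement over $N$ steps,
\[
b=\tc_N-R^N\tc_0=B^c,\qquad B=\sum_{0\le t<N}A^{N-1-t}a_t\in\Z^d .
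\]
It is bounded, and $|B|\le e^{CN}$. We claim that there are $\gamma>0$ and events $\mathcal G_N$, of probability tending to one, whose intersection with each level set of $b$ has probability at most $e^{-\gamma N}$.

Suppose that $x$ and $x'$ have the same $b$. By Lemma~\ref{arith}(a), their vectors $B$ agree modulo $V_2$. So the $V_1$-component of $A^t(\bar x-\bar x')$ is bounded at $t=0$ and at $t=N$, and hence in between. For any fixed $\epsilon$, the $\pi$-image of a level set of $b$ is therefore covered by a bounded number of $(N,\epsilon)$-Bowen balls. By the Brin--Katok theorem \cite{BK}, there are $\epsilon,\gamma>0$ such that the $(N,2\epsilon)$-Bowen ball about $\pi x$ has $\pi_*\mu$-measure at most $e^{-2\gamma N}$, with probability tending to one. This proves the claim.

Take $N$ to be a large constant multiple of $n$, and put $J_0=[-N,2N)$. Choose $m=O(\log n)$ with $Ne^{-\kappa_0m}\to0$, and let
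\[
Y=\big(S^m_0,\ S^m_N,\ \Q_{2m}(b)\big).
\]
This variable takes at most $n^C$ values. Write it as $(S^m_0,W,Q)$, where $Q=\Q_m(\tc_N)$ and $W$ is a function of $a_{J_0}$. By the chain rule, Proposition~\ref{markov}, \eqref{grid} and Fano's inequality,
\[
I(\tc_0;a_{J_0}\mid Y)\le I(\tc_0,Q;a_{J_0}\mid S^m_0,W)\le I(\tc_0;a_{J_0}\mid S^m_0)+H(Q\mid\tc_0,W)\to0 .
\]
In the same way, $I(\tc_N;a_{J_0}\mid Y)\to0$. Let $\lambda'_Y$ be the law of $\tc_N$ given $Y$. Since $\tc_N=R^N\tc_0+b$ and $b$ is a function of $a_{J_0}$, Pinsker's inequality gives $\E\|\tau_bR^N_*\lambda_Y-\lambda_Y'\|\to0$. So there are $\epsilon_n\to0$ and an event $\mathcal G\subset\mathcal G_N$, of probability tending to one, on which
\[
\|\tau_bR^N_*\lambda_Y-\lambda_Y'\|\le\epsilon_n .
\]

Call a value $y$ of $Y$ good if $\mathcal G\cap\{Y=y\}$ has probability at least $e^{-\gamma N/2}$. Then $Y$ is good with probability tending to one. For good $y$, the displacement takes at least $e^{\gamma N/2}$ values on this event. Two of them, $b\ne b'$, are within $Ce^{-\gamma N/(4k)}\le8^{-n}$ of each other. Put $v(y)=R^{-N}(b-b')$. Then
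\[
\|\tau_{v(y)}\lambda_y-\lambda_y\|\le2\epsilon_n,
\]
and Lemma~\ref{arith}(a) gives the lower bound on the coordinates of $v(y)$. Let $\mathcal V$ be the set of these vectors. For the other values $y$, let $v(y)$ be any element of $\mathcal V$. Put $v_0=v(Y)$, and let $v_t$ be $v_0$ evaluated on the process shifted by $t$.

We now apply Lemma~\ref{ratio} four times. Each time, adding the vector to $\tc_0$ rarely changes the conditioning, by \eqref{grid}. Using $Y$ and $J_0$, we get $D_{J_0}(v_0)\to1$. By \eqref{grid} again, $v_t$ agrees with a function of $(a_J,S^n)$ with probability tending to one, whenever $J$ contains $J_0$ and $J_0+t$. Using $S^n$ and $J_0$, we get $\E\|\tau_{v_0}\lambda_{S^n}-\lambda_{S^n}\|\to0$. Hence $D_J(v_0)\to1$ for every $n$-admissible $J\supset J_0$.

Finally let $J=[-2T,2T)$ and $0\le t<T$. Given $a_J$, the map $\tc_0\mapsto\tc_t$ is an isometry with linear part $R^t$. By stationarity, $D_J(R^{-t}v_t)$ has the same law as $D_{J-t}(v_0)$, so it tends to $1$. Lemma~\ref{ratio}, applied to $S^n$ and $J$, finishes the proof.
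\end{proof}

\subsection{Proof of Theorem~\ref{regular}}
If $q$ is a probability density on $E^c$, then $|\widehat{\sqrt q}(\xi)|^2d\xi$ is a probability measure, which we call the \textit{spectrum} of $q$. Let $\sigma_Y$ be the spectrum of $\lambda_Y$. Since $\|\sqrt q-\sqrt{q'}\|_2^2\le\|q-q'\|$, we have
\begin{equation}\label{hellinger}
2\int\big(1-\cos2\pi\langle\xi,u\rangle\big)\,d\sigma_Y(\xi)\le\|\tau_u\lambda_Y-\lambda_Y\| .
\end{equation}

\medskip\noindent\textit{Step 1: the spectrum lies in few balls.}
For a constant vector $u$ with $|u|\le\rho^2$, the smoothness of the density of $\zeta$ gives $\|\tau_up_J-p_J\|\le C\rho$, so $D_J(u)\to1$. Apply Lemma~\ref{ratio} and average \eqref{hellinger} over these $u$. This shows that $\E\,\sigma_{S^n}\{|\xi|>\rho^{-3}\}\to0$. By Lemma~\ref{periods} and \eqref{hellinger}, the random set
\[
\mathcal R=\Big\{\xi:\ |\xi|\le\rho^{-3},\quad\frac1T\sum_{0\le t<T}\cos2\pi\langle\xi,R^{-t}v_t\rangle\ge\frac12\Big\}
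\]
then satisfies $\E\,\sigma_{S^n}(\mathcal R)\to1$.

Let $\xi_1,\dots,\xi_p\in\mathcal R$ be $2^{Cn}$-separated, with $C$ large. For $v\in\mathcal V$ and $l\ne l'$, the function $t\mapsto\langle\xi_l-\xi_{l'},R^{-t}v\rangle$ has the form $\operatorname{Re}\sum_jz_j\omega_j^t$ with $T\le|z|\le\rho^{-3}$. The lower bound uses that every coordinate of $v$ is bounded below. By Cauchy--Schwarz and Lemma~\ref{expsum},
\[
\frac{p^2}4\le\sum_{v\in\mathcal V}\frac1T\sum_{0\le t<T}\Big|\sum_{l=1}^pe^{2\pi i\langle\xi_l,R^{-t}v\rangle}\Big|^2\le|\mathcal V|\big(p+p^2T^{-\sigma}\big).
\]
The exponent $\sigma$ depends on $K$, but $|\mathcal V|\le n^C$, so $|\mathcal V|T^{-\sigma}\to0$. Thus $p\le8|\mathcal V|$ for large $n$, and $\mathcal R$ is covered by $n^C$ balls of radius $2^{Cn}$.

For each value of $S^n$, choose a realization of $\mathcal R$ of largest $\sigma_{S^n}$-measure. Let $\Sigma$ be the union of these sets. It is not random, and there is $C_2$, independent of $K$, such that
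\begin{equation}\label{sigma}
\E\,\sigma_{S^n}(\Sigma)\to1,\qquad\Sigma\text{ is covered by $2^{C_2n}$ balls of radius $2^{C_2n}$.}
\end{equation}

\medskip\noindent\textit{Step 2: passing to longer words.}
Let $\ell$ be a constant multiple of $n$, chosen independently of $K$, with
\[
\ell\ge\max(1,C_2)\,n,\qquad T':=\lfloor e^{\kappa_0\ell/4}\rfloor\ge n2^{C_2n}.
\]
Since $K$ is large, $\rho\le4^{-\ell}$. Fix a probability density on $E^c$ whose Fourier transform is supported in the unit ball, and dilate it by $4^\ell$. Let $G$ be its convolution with the indicator of the $8^\ell$-neighborhood of $\Sigma$. Then $0\le G\le1$. Moreover $G\to1$ uniformly on $\Sigma$, and $G\to0$ uniformly outside the $2\cdot8^\ell$-neighborhood $\Sigma'$ of $\Sigma$. The Fourier multiplier $G$ has norm at most one on $L^2$, and its convolution kernel is supported in the ball of radius $4^{-\ell}$.

Put $f_J=\sqrt{p_J}$ and $\sigma^J=\sum_w|\widehat{f_J}(w,\xi)|^2d\xi$. We claim that, for $j\in\{n,\ell\}$ and every $j$-admissible $J$,
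\begin{equation}\label{local}
\int G\,d\sigma^J=\E\int G\,d\sigma_{S^j}+o(1).
\end{equation}
By \eqref{grid}, the part of $f_J$ within $4^{-\ell}$ of $\partial\Q_j$ has $L^2$ norm $o(1)$. Once it is removed, the multiplier does not couple different cubes. So the left side equals, up to $o(1)$,
\[
\sum_w\sum_{Q\in\Q_j}\int G\,\big|\widehat{1_Qf_J}(w,\xi)\big|^2d\xi=\E\int G\,d\sigma_{(a_J,S^j)} .
\]
Proposition~\ref{markov} and Pinsker's inequality allow us to replace $(a_J,S^j)$ by $S^j$. This proves \eqref{local}.

The interval $[-\ell,\ell)$ is both $n$-admissible and $\ell$-admissible. Hence \eqref{sigma} and \eqref{local} give $\E\int G\,d\sigma_{S^\ell}\to1$. Using \eqref{local} once more, we find that $\sigma^J(\Sigma')\to1$ uniformly over all $\ell$-admissible $J$.

\medskip\noindent\textit{Step 3: rotation removes the high frequencies.}
Let $J=[-2T',2T')$. For $0\le t<T'$, the interval $J-t$ is $\ell$-admissible, and $\sigma^{J-t}=R^t_*\sigma^J$ by stationarity and \eqref{walk}. Therefore
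\[
\int\frac1{T'}\,\#\{0\le t<T':R^t\xi\in\Sigma'\}\;d\sigma^J(\xi)\longrightarrow1 .
\]
The set $\Sigma'$ is covered by $2^{C_2n}$ balls of radius $3\cdot8^\ell$. By Lemma~\ref{arith}(c), the points $R^t\xi$, $0\le t<T'$, are $(T')^{-C}|\xi|$-separated. So there is $C_3$, independent of $K$, such that for $|\xi|>2^{C_3n}$ each ball contains at most one of them. For such $\xi$ the integrand is at most $1/n$. It follows that $\sigma^J\{|\xi|\le2^{C_3n}\}\to1$.

Put $C_1=C_3+1$. By Plancherel's theorem, $\|\tau_uf_J-f_J\|_2\to0$ uniformly for $|u|\le2^{-C_1n}$. Since
\[
\|\tau_u\lambda-\lambda\|\le\|\tau_up_J-p_J\|\le2\|\tau_uf_J-f_J\|_2,
\]
the theorem follows. \qed

\section{Equilibrium measures of positive entropy}\label{sec:positive}

Theorem~\ref{holder} will follow from the next statement, which holds under (H).

\begin{theorem}\label{general}
A H\"older potential has at most one ergodic equilibrium measure $\mu$ with $h(\pi_*\mu)>0$. Such a measure has full support.
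\end{theorem}

Let $\mu$ and $\nu$ be two such measures, possibly equal. Choose $C_1$ so that Theorem~\ref{regular} holds for both. Fix a large $K$, put $r=2^{-C_1n}$ and $\rho=2^{-Kn}$, and let $n\to\infty$. The next lemma joins either measure to a central disc with accuracy $\rho$, by a jump that is usually only polynomial in $1/r$.

\begin{lemma}\label{coupling}
For each $z\in\T^d$ there is a random triple $(p,w,e)$ with the following properties.
\begin{enumerate}
\item The point $p$ has law $\mu$, and $w$ is uniform in the ball of radius $r$ in $E^c$.
\item Given $c_0(p)$, the variables $p$ and $w$ are independent.
\item The vector $e\in\R^d$ is a lift of $p-z-w$, with $|e^c|\le\rho$ and $|e|\le\rho^{-C}$.
\item With probability tending to one, uniformly in $z$, we have $|e|\le r^{-C}$.
\end{enumerate}
The same holds for $\nu$.
\end{lemma}

\begin{proof}
Draw $c'$ from $\lambda$, independently of $w$. By Lemma~\ref{arith}(b), there is $B=B(c')\in\Z^d$ with $|B|\le r^{-C}$ and $|\bar z^c+B^c-c'|\le r^2$. The law of $c''=\bar z^c+B^c+w$ is within $O(r)$ of that of $c'+w$ in total variation. By Theorem~\ref{regular}, it is within $o(1)$ of $\lambda$. So there is a variable $\tc$ of law $\lambda$ that equals $c''$ with probability tending to one.

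Given $\tc$, and independently of everything else, draw $p$ from the conditional law of $x$ given $\tc_0=\tc$. Then (1) holds. So does (2), because $x$ and $\tc_0$ are independent given $c_0$. If $\tc=c''$, take $e=\bar p-\bar z-B-w$, whose central component is $c_0(p)-\tc$. Otherwise take the lift given by Lemma~\ref{arith}(b) with $\delta=\rho$.
\end{proof}

\subsection{Proof of Theorem~\ref{general}}
Suppose that either $\mu\ne\nu$, or $\mu=\nu$ does not have full support. In the first case let $z$ be any point, and in the second choose $z\notin\supp\mu$. Put $\mu_i=\mu$ for even $i$ and $\mu_i=\nu$ for odd $i$. We will construct a random orbit that violates \eqref{free}.

Fix an integer $M>8C_0$, and let
\[
T=\lfloor\rho^{-\kappa_1/2}\rfloor,\qquad T_*=(2M+3)T .
\]
Let $L$ be a large constant multiple of $n$, chosen independently of $K$. Draw independent times $t_1,\dots,t_M$, with $t_i$ uniform in $[2iT,(2i+1)T)$, and write $\mathbf t=(t_i)$.

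Given $\mathbf t$, define a sequence $(y_t)_{0\le t<T_*}$ as follows. Draw $y_0$ from $\mu_0$ and follow its orbit. On reaching time $t_i$, the point $p=Ay_{t_i-1}$ has law $\mu_{i-1}$. Conditionally on $p$, draw $w$ and a jump from Lemma~\ref{coupling}, applied to $\mu_{i-1}$ and $A^{-L}z$. Put
\[
y_{t_i+j}=A^{j-L}z+R^jw\qquad(0\le j<2L).
\]
The vector $R^{2L}w$ is again uniform in the ball of radius $r$. Conditionally on it, draw a point $p'$ and a jump from Lemma~\ref{coupling}, applied to $\mu_i$ and $A^Lz$. Put $y_{t_i+2L}=p'$ and follow the orbit of $p'$. Let $x$ be the shadow of $y$, and let $\mathbf a$ be the digit word of $x$ on $[0,T_*)$.

\medskip\noindent\textit{The cost of the junctions.}
Condition on $\mathbf t$. Each $p'$ has law $\mu_i$, and it is independent of the earlier points given $c_0(p')$. By Lemma~\ref{lower}, a segment of length $j$ starting at $p'$ contributes at least $j(h(\mu_i)+\int\varphi\,d\mu_i)=jP$ to the free energy. The same is true of the initial segment. Thus
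\[
\mathcal F(y\mid\mathbf t)\ge T_*P-CMn .
\]
We compare $x$ and $y$ by Lemma~\ref{compare} and \eqref{shadow}. The central term in \eqref{shadow} is at most $2M\rho$, and $T_*(2M\rho)^{\kappa_1}\to0$. Each of the $2M$ jumps $e$ satisfies
\[
\E\min\big(1,e^{-\kappa|j|}|e|\big)\le\min\big(1,e^{-\kappa|j|}r^{-C}\big)+o(1)\min\big(1,e^{-\kappa|j|}\rho^{-C}\big).
\]
The sum over $j\in\Z$ of the $\kappa_1$-th powers is at most $Cn+o(Kn)$. So for large $n$,
\begin{equation}\label{cost}
\mathcal F(x\mid\mathbf t)\ge T_*P-C_4Mn,
\end{equation}
where $C_4$ does not depend on $K$.

\medskip\noindent\textit{The gain from the junctions.}
Fix a small $\epsilon>0$, and let $\hat c$ be $c_0(x_0)$ rounded to precision $\epsilon$. The data $(\mathbf a,\hat c)$ determine points $\hat x_t$ with $d(\hat x_t,x_t)\le C\epsilon$ for $T\le t\le T_*-T$. We claim that they locate each $t_i$ to within $\sqrt T$, with probability tending to one. Consider the window $W_i=[2iT-T/3,(2i+1)T+T/3]$. In it, $d(x_t,y_t)\le\epsilon$ except at times within $O(\log T)$ of $t_i$.

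If $\mu\ne\nu$, choose a continuous $g$ with $\int g\,d\mu_{i-1}=-1$ and $\int g\,d\mu_i=1$. Apply Birkhoff's theorem backward from $p$ and forward from $p'$. With probability tending to one, the following holds for all subintervals of $W_i$ of length at least $\sqrt T$: the sum of $g(\hat x_t)$ is negative on those that end at $t_i$, and positive on those that begin at $t_i$. The partial sums of $g(\hat x_t)$ over $W_i$ then attain their minimum within $\sqrt T$ of $t_i$.

If $\mu=\nu$ and $z\notin\supp\mu$, then by the choice of $L$, the point $x_{t_i+L}$ is within $\epsilon$ of $z$ with probability tending to one. On the other hand, $x_t$ is within $\epsilon$ of $\supp\mu$ for $t\in W_i$ with $|t-t_i|\ge\sqrt T$. So a time in $W_i$ at which $\hat x_t$ is closest to $z$ locates $t_i$. This proves the claim.

By Fano's inequality, $H(\mathbf t\mid\mathbf a,\hat c)\le(\frac12+o(1))M\log T$. Since $H(\mathbf t)=M\log T$ and $H(\hat c)$ is bounded, $I(\mathbf a;\mathbf t)\ge\frac13M\log T$ for large $n$. Together with \eqref{cost}, this gives
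\[
\mathcal F(x)\ge T_*P+\tfrac13M\log T-C_4Mn .
\]
Now $\log T\sim\frac12\kappa_1Kn\log2$. If $K$ was chosen large enough, then $C_4n\le\frac1{12}\log T$. Hence
\[
\mathcal F(x)\ge T_*P+\tfrac14M\log T>T_*P+C_0\log T_*
\]
for large $n$, contradicting \eqref{free}. \qed

\subsection{Proof of Theorem~\ref{holder}}
Here $\pi$ is the identity, so the first assertion is Theorem~\ref{general}. If $\sup_\mu\int\varphi\,d\mu<P$, then every equilibrium measure has positive entropy. There is then just one ergodic equilibrium measure, and hence just one equilibrium measure. The last assertion follows from $P\ge h_{top}(A)+\min\varphi$. \qed

\section{Equilibrium measures of zero entropy}\label{sec:zero}

We perturb a measure by convolution, an operation that Berg \cite{Berg} used for the measure of maximal entropy.

\begin{lemma}\label{convolve}
Let $0<\alpha\le2$. Suppose that a $C^\alpha$ potential has an equilibrium measure $\mu$ with $h(\pi_*\mu)=0$. Then \eqref{freeze} holds for all invariant probability measures $\eta$ on $X_1$.
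\end{lemma}

\begin{proof}
Let $\mu_\pm$ be the image of $\mu\times\eta$ under $(x,y)\mapsto x\pm y$. The homomorphism $(x,y)\mapsto(x\pm y,\pi x)$ on $\T^d\times X_1$ has finite kernel, so it preserves entropy. Therefore
\[
h(\mu)+h(\eta)\le h(\mu_\pm)+h(\pi_*\mu)=h(\mu_\pm).
\]
Since $h(\mu_\pm)+\int\varphi\,d\mu_\pm\le h(\mu)+\int\varphi\,d\mu$, we obtain
\[
2h(\eta)\le\iint\big(2\varphi(x)-\varphi(x+y)-\varphi(x-y)\big)\,d\mu\,d\eta\le C\int d(y,0)^\alpha\,d\eta. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{criterion}}
Theorem~\ref{holder} shows that (1) implies (2), and Lemma~\ref{convolve} shows that (2) implies (3). Assume (3). Choose $\psi\in C^\alpha$ with $\psi(0)=0$ and $\psi\ge Cd(\cdot,0)^\alpha$, and put $\varphi(x)=-\psi(2x)$. Doubling commutes with $A$ and preserves entropy, so \eqref{freeze} gives $P(\varphi)\le0$. Every periodic orbit among the points with $2x=0$ therefore carries an equilibrium measure. There are at least two such orbits. \qed

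\subsection{Proof of Theorem~\ref{smooth}}
We may assume that $\alpha\le2$. By Theorem~\ref{general} and Lemma~\ref{convolve}, it is enough to show that \eqref{freeze} fails on $X_1$. Replacing $\T^d$ by $X_1$, we may assume that $A$ is irreducible. Here $E^c=\C$, and $R$ is multiplication by a number $\omega$ that is not a root of unity.

Suppose that \eqref{freeze} holds. Then $\psi=-Cd(\cdot,0)^\alpha$ has pressure zero. We will contradict \eqref{partition} for $\psi$ by constructing orbits that leave $0$ and return extremely close to it at small cost. At each step the cost doubles, while the logarithm of the return distance more than doubles in size.

Fix $1<\beta<\alpha$ and a nonzero $B\in\Z^d$ with $|B^c|\le1/16$. Starting from $w_0=B^c$, define a sequence $w_i\in E^c$ as follows. Let $\delta_i=|w_i|$, and let $q_i$ be the least positive integer with $|\omega^{q_i}-1|\le\delta_i^\beta$. Put
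\[
g_i=4^iq_i,\qquad w_{i+1}=(1-R^{-g_i})w_i .
\]
By Dirichlet's theorem $q_i\le C\delta_i^{-\beta}$, and by construction $0<\delta_{i+1}\le4^i\delta_i^{1+\beta}$. Induction gives $\delta_i\le16^{-i-1}$, and hence $\delta_{i+1}\le\delta_i^{3/2}$. So $4^i=\delta_i^{-o(1)}$, and the $q_i$ are nondecreasing. Since $1+\beta>2$ and $\beta<\alpha$, it follows that
\begin{equation}\label{growth}
g_{i+1}\ge4g_i,\qquad\sum_ig_i^{1/\alpha}\delta_i<\infty,\qquad2^{-i}\log(1/\delta_i)\to\infty .
\end{equation}

Let
\[
u_i=-\prod_{j<i}(1-A^{-g_j})B^u\in E^u .
\]
By irreducibility, $A$ is diagonalizable and $B^u\neq0$. Thus $|u_i|$ is bounded above and away from zero. We claim that the orbit of $u_i$ can be written modulo $\Z^d$ as
\begin{equation}\label{block}
A^tu_i=r^{(i)}_t+1_{t\ge0}R^tw_i,\qquad\text{with}\quad\sum_{t\in\Z}|r^{(i)}_t|^\alpha\le C2^i .
\end{equation}
For $i=0$, take $r^{(0)}_t=-A^tB^u$ for $t<0$ and $r^{(0)}_t=A^tB^s$ for $t\ge0$. This sequence is summable. Let $(\Delta_jr)_t=r_t-r_{t-g_j}$, and let $s^{(j)}_t=1_{0\le t<g_j}R^{t-g_j}w_j$. We may take $r^{(i+1)}=\Delta_ir^{(i)}+s^{(i)}$, so that
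\[
r^{(i)}=\Delta_0\cdots\Delta_{i-1}r^{(0)}+\sum_{j<i}\Delta_{j+1}\cdots\Delta_{i-1}s^{(j)} .
\]
By \eqref{growth}, the subset sums of the $g_l$ are distinct. The first term is therefore the convolution of $r^{(0)}$ with a sequence having $2^i$ nonzero entries, all $\pm1$. By Young's inequality, its $\ell^\alpha$ norm is at most $C2^{i/\alpha}$. The subset sums of the $g_l$ with $l>j$ are at least $g_j$ apart. So the $j$-th term of the sum consists of at most $2^i$ disjointly supported translates of $\pm s^{(j)}$, and its $\ell^\alpha$ norm is at most $2^{i/\alpha}g_j^{1/\alpha}\delta_j$. Summing over $j$ proves \eqref{block}.

Fix an integer $M>C_0$, where $C_0$ is the constant of Lemma~\ref{pressure} for $\psi$. Put $T=\lfloor\delta_i^{-\alpha}\rfloor$ and $T_*=(2M+3)T$. For each choice of integers $t_l\in[2lT,(2l+1)T)$, $1\le l\le M$, let
\[
x_{\mathbf t}=\sum_{l=1}^MA^{-t_l}u_i\in E^u .
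\]
By \eqref{block} and \eqref{growth}, $|\psi_{T_*}(x_{\mathbf t})|=O(2^i+T\delta_i^\alpha)=o(\log T)$ as $i\to\infty$.

These $T^M$ points are $(T_*,\epsilon)$-separated in the torus, for some $\epsilon>0$ independent of $i$. To see this, let $l$ be the first index at which $\mathbf t$ and $\mathbf t'$ differ, say $t_l<t'_l$, and put $D=x_{\mathbf t}-x_{\mathbf t'}$. Then $|D|=O(e^{-\kappa T})$, while
\[
A^{t_l}D=(1-A^{t_l-t_l'})u_i+O(e^{-\kappa T})
\]
is bounded away from zero. So for small $\epsilon$ there is $0\le t\le t_l$ with $\epsilon<|A^tD|\le\|A\|\epsilon$. At this time, $|A^tD|$ is the distance between the two orbits in the torus.

Now \eqref{partition} gives $T^{M-o(1)}\le T_*^{C_0}$, which is false for large $i$. Thus \eqref{freeze} fails, and every equilibrium measure $\mu$ of the original potential has $h(\pi_*\mu)>0$. Theorem~\ref{general} completes the proof. \qed

\begin{thebibliography}{99}

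\bibitem{Baker}
A.~Baker.
\newblock {\em Transcendental number theory}.
\newblock Cambridge University Press, 1975.

\bibitem{Berg}
K.~R. Berg.
\newblock Convolution of invariant measures, maximal entropy.
\newblock {\em Math. Systems Theory}, 3:146--150, 1969.

\bibitem{Bowen}
R.~Bowen.
\newblock {\em Equilibrium states and the ergodic theory of Anosov diffeomorphisms}.
\newblock Lecture Notes in Mathematics, Vol. 470. Springer, 1975.

\bibitem{BK}
M.~Brin and A.~Katok.
\newblock On local entropy.
\newblock In {\em Geometric dynamics}, Lecture Notes in Mathematics, Vol. 1007, pages 30--38. Springer, 1983.

\bibitem{CRH}
P.~D. Carrasco and F.~Rodriguez Hertz.
\newblock Equilibrium states for center isometries.
\newblock arXiv:2103.07323.

\bibitem{CPZ}
V.~Climenhaga, Ya.~Pesin, and A.~Zelerowicz.
\newblock Equilibrium measures for some partially hyperbolic systems.
\newblock {\em J. Mod. Dyn.}, 16:155--205, 2020.

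\bibitem{CT}
V.~Climenhaga and D.~J. Thompson.
\newblock Unique equilibrium states for flows and homeomorphisms with non-uniform structure.
\newblock {\em Adv. Math.}, 303:745--799, 2016.

\bibitem{CoverThomas}
T.~M. Cover and J.~A. Thomas.
\newblock {\em Elements of information theory}.
\newblock Wiley, second edition, 2006.

\bibitem{KS}
A.~Katok and R.~J. Spatzier.
\newblock Invariant measures for higher-rank hyperbolic abelian actions.
\newblock {\em Ergodic Theory Dynam. Systems}, 16(4):751--778, 1996.

\bibitem{Katznelson}
Y.~Katznelson.
\newblock Ergodic automorphisms of $T^n$ are Bernoulli shifts.
\newblock {\em Israel J. Math.}, 10:186--195, 1971.

\bibitem{Lind}
D.~A. Lind.
\newblock Dynamical properties of quasihyperbolic toral automorphisms.
\newblock {\em Ergodic Theory Dynam. Systems}, 2(1):49--68, 1982.

\bibitem{LS}
E.~Lindenstrauss and K.~Schmidt.
\newblock Invariant sets and measures of nonexpansive group automorphisms.
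\newblock {\em Israel J. Math.}, 144:29--60, 2004.

\bibitem{Marcus}
B.~Marcus.
\newblock A note on periodic points for ergodic toral automorphisms.
\newblock {\em Monatsh. Math.}, 89:121--129, 1980.

\bibitem{Newhouse}
S.~E. Newhouse.
\newblock Continuity properties of entropy.
\newblock {\em Ann. of Math. (2)}, 129(2):215--235, 1989.

\bibitem{Pavlov}
R.~Pavlov.
\newblock On non-uniform specification and uniqueness of the equilibrium state in expansive systems.
\newblock {\em Nonlinearity}, 32(7):2441--2466, 2019.

\bibitem{SV}
R.~Spatzier and D.~Visscher.
\newblock Equilibrium measures for certain isometric extensions of Anosov systems.
\newblock arXiv:1510.04624.

\bibitem{Stein}
E.~M. Stein.
\newblock {\em Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}.
\newblock Princeton University Press, 1993.

\end{thebibliography}

\end{document}
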